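\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\dcc}{d_{\textup{cc}}}
\newcommand{\Bcc}{B_{\textup{cc}}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\nd}[1]{\lVert#1\rVert_\delta}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

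\begin{document}

\title{Control balls of infinite topological type\\ for polynomial H\"ormander vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\H=\{X_1,\dots,X_m\}$ be a family of H\"ormander vector fields in $\R^n$. By the ball-box theorem, a small control ball lies between two topological cells of comparable size. It is a long-standing problem whether the ball is itself a cell. We show that the answer is negative, even for polynomial and pointwise independent vector fields. In our example every ball and every sphere centered at the origin, whatever its radius, has infinite-dimensional cohomology. The proof rests on an inequality which forces almost minimizing paths to solve a prescribed system of algebraic differential equations with high accuracy.

As an application, we prove that the Carnot--Carath\'eodory distance of a suitable free Carnot group is not definable in any o-minimal structure. In fact it defines the integers.
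\end{abstract}

\tableofcontents

\section{Introduction and main results}

This paper is about the shape of the balls defined by a family $\H=\{X_1,\dots,X_m\}$ of vector fields in $\R^n$ satisfying H\"ormander's condition. Let $\dcc$ be the control distance, that is, the sub-Riemannian distance for which the $X_j$ are orthonormal, and let $\Bcc(x,r)$ be its open balls. The ball-box theorem of Nagel, Stein and Wainger \cite{NSW} provides, for small $r$, an embedding $E$ of the Euclidean unit ball such that
\begin{equation}\label{ballbox}
\Bcc(x,C^{-1}r)\subset E(B_{\textup{Euc}}(1))\subset \Bcc(x,Cr).
\end{equation}
Montanari and Morbidelli \cite{MM12,MM14} obtained \eqref{ballbox} from almost exponential maps under very weak regularity assumptions. These inclusions are all that is needed for the doubling property and the Poincar\'e inequality, but they describe a ball only up to the factor $C$.

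For smooth vector fields and a fixed center, the nilpotent approximation \cite{Bel} allows one to let $C\to1$ as $r\to0$, with $E$ a topological embedding. One is thus led to ask whether $C=1$ is possible:
\begin{quote}
\emph{Is every sufficiently small control ball homeomorphic to a Euclidean ball, and every sufficiently small sphere to $S^{n-1}$?}
\end{quote}
This is one of the open problems in Chapter 10 of Montgomery's book \cite{Mon02}, and a positive answer is conjectured in \cite{LD}. We show that the answer is negative. The failure is not caused by a lack of regularity, and it is not confined to exceptional radii.

\begin{theorem}\label{main}
There are $n\in\mathbb N$ and a family $\H$ of polynomial vector fields in $\R^n$ which are linearly independent at every point, generate a nilpotent Lie algebra, satisfy H\"ormander's condition, and have the following property. For every $r>0$, each of the sets
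\[
\{y:\dcc(0,y)<r\},\qquad \{y:\dcc(0,y)\le r\},\qquad \{y:\dcc(0,y)=r\}
\]
has infinite-dimensional \v{C}ech cohomology with coefficients in $\Z/7$.

In particular, no ball centered at the origin is contractible, or even homotopy equivalent to a finite complex, and no sphere centered at the origin is a topological manifold.
\end{theorem}

Let us explain where the topology comes from. Our family has an isometry of order $7$ fixing the origin. By Smith theory, it is enough to show that its fixed set $\Sigma$ meets each ball in infinitely many separate pieces. The family projects onto the Heisenberg group, and the points of $\Sigma$ that matter are reached by paths whose planar projection is nearly a circle. For suitable polynomials $P$ we include the coordinate
\[
z_P=\int\abs{P}^2\,(x^2\,d\bar x+t\,dx),
\]
where $(x,t)\in\C\times\R$ are the Heisenberg coordinates. The symmetry forces $z_P=0$ on $\Sigma$. On the other hand, along each Heisenberg circle the weight $x^2\,d\bar x+t\,dx$ takes its values in a half-plane. Hence $P$ must almost vanish along every almost minimizing path ending on $\Sigma$. In this way we can impose algebraic differential equations on such paths. We choose a system whose relevant solutions are labelled by integers and come arbitrarily close to every sphere. Each solution produces an isolated piece.

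Concerning earlier work, the balls of a Carnot group are cells, thanks to the dilations; the finer regularity of their boundaries is studied in \cite{LDNG}. Baryshnikov \cite{Bar} claimed a positive answer to the question above, but his argument is known not to cover abnormal minimizers, see \cite{LD}. To our knowledge the general case has remained open. Some ingredients of our proof have known antecedents. The estimate for the time spent going backwards along a path comes from the theory of abnormal minimizers of Montgomery \cite{Mon94} and Liu and Sussmann \cite{LS}. The square of a polynomial is used as an integrand in the nonsmooth minimizer of \cite{CJM}. Hakavuori \cite{Hak} realized trajectories of polynomial equations as abnormal curves. Singling out the integers through the solvability of differential equations is a device from logic, see \cite{DL}. The new points are the use of a symmetry to turn such constraints into topology, and a quantitative form of the constraints which is strong enough to work at every radius.

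Our main application concerns the tameness of the distance. For analytic vector fields without nontrivial abnormal minimizers, small spheres are subanalytic \cite{Agr}. This fails in the flat Martinet case \cite{ABCK}, and one has since looked for a larger tame class, such as the log-exp category, containing sub-Riemannian distances; see \cite{BT}. The natural general framework for such a class is o-minimality \cite{vdD}. We show that no o-minimal structure can serve, even for Carnot groups.

\begin{theorem}\label{carnot}
There is a free Carnot group $\F$ whose Carnot--Carath\'eodory unit ball $B_\F$ has the following properties in exponential coordinates.
\begin{itemize}
\item[(i)] Some real algebraic subset of $\F$ meets $B_\F$ in infinitely many connected components. Consequently the ball, the sphere and the distance are not definable in any o-minimal expansion of the real field.
\item[(ii)] The set $\Z$ is definable, with parameters, in the structure $(\R,+,\cdot,B_\F)$.
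\end{itemize}
\end{theorem}

We end with a comment on the scope of these results. The inclusions \eqref{ballbox} and their variants have proved very stable under loss of regularity; see \cite{BBP,MM14,Tur} and the recent \cite{EBLD}. Theorem~\ref{main} shows that, even in the most regular situation, they cannot be improved to an equality. Our example has $315$ vector fields and very large dimension, and we have not tried to reduce either. We do not know whether similar examples exist in low dimension or among equiregular structures.

\section{Preliminary facts on almost circular paths}

\subsection{Triangular families and their symmetries}

\paragraph{Vector fields and the control distance.}
A family of vector fields $X_1,\dots,X_m$ in $\R^D$ is called \emph{triangular} if, for a suitable ordering of the coordinates, the equation $\dot y=\sum_j u_jX_j(y)$ reads
\begin{equation}\label{triang}
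\dot y_k=u_k\quad(k\le m),\qquad \dot y_k=\sum_{j=1}^m P_{kj}(y_1,\dots,y_{k-1})\,u_j\quad(k>m),
\end{equation}
with polynomials $P_{kj}$. We call $y_1,\dots,y_m$ the \emph{horizontal coordinates}. A \emph{horizontal path} is a solution of \eqref{triang} with bounded measurable control $u$, and its length is $\int\abs u$. By induction on $k$, all coordinates along a horizontal path issuing from the origin are bounded in terms of its length.

Let $\Orb$ be the set of endpoints of horizontal paths issuing from the origin. For $p\in\Orb$ let $\varrho(p)$ be the infimum of the lengths of those ending at $p$, and put $\varrho=+\infty$ outside $\Orb$. The following standard fact, proved in the appendix, spares us from checking H\"ormander's condition in $\R^D$.

\begin{lemma}\label{orbit}
Let $X_1,\dots,X_m$ be a triangular family.
\begin{itemize}
\item[(a)] There are a polynomial bijection $\iota\colon\R^n\to\Orb$ with $\iota(0)=0$ and polynomial vector fields $\widetilde X_j$ in $\R^n$ which are $\iota$-related to the $X_j$. They are pointwise independent, generate a nilpotent Lie algebra and satisfy H\"ormander's condition. The map $\iota$ identifies horizontal paths having the same control, so that $\dcc(0,\cdot)=\varrho\circ\iota$. Closed balls of $\dcc$ are compact.
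\item[(b)] There are a free Carnot group $\F$ with $m$ generators and a polynomial map $\Pi\colon\F\to\R^D$ with image $\Orb$, such that $\varrho(p)$ is the distance in $\F$ from the identity to $\Pi^{-1}(p)$.
\end{itemize}
\end{lemma}

\paragraph{Fixed sets.}
We use the Smith--Floyd inequality in the following form; see \cite{Flo} and \cite[Theorem III.7.9]{Bre}.

\begin{theorem}\label{smith}
Let $Y$ be a subset of $\R^n$, let $\ell$ be a prime and let $\sigma$ be a homeomorphism of $Y$ with $\sigma^\ell=\mathrm{id}$ and fixed set $Y^\sigma$. Then
\[
\sum_k\dim\check H^k(Y^\sigma;\Z/\ell)\le\sum_k\dim\check H^k(Y;\Z/\ell).
\]
\end{theorem}

Recall that $\check H^0$ is the space of locally constant functions. Thus, if $Y^\sigma$ contains infinitely many disjoint nonempty subsets which are both open and closed in it, then the cohomology of $Y$ is infinite-dimensional.

\subsection{Almost circular loops}

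Fix $A\ge2$. Throughout, $C$ and $c$ denote positive constants depending only on $A$, and the same is true of the constants in $O(\cdot)$.

Let $x\colon[0,L]\to\C$ be Lipschitz, with $x(0)=x(L)=0$ and $\abs{\dot x}\le1$. Put
\begin{equation}\label{beta}
t(\tau):=\frac12\int_0^\tau\im(\bar x\dot x),\qquad T:=t(L),\qquad \beta:=x^2\,\dot{\bar x}+t\,\dot x .
\end{equation}
Note that $\abs{x}\le\tau$, $\abs t\le\tau^2/4$ and $\abs\beta\le2\tau^2$.

\begin{definition}
The loop $x$ is \emph{$\delta$-circular} if $A^{-1}\le T\le A$ and $L\le\sqrt{4\pi T}+\delta$.
\end{definition}

\begin{lemma}\label{circle}
Let $x$ be $\delta$-circular, with $0<\delta\le c$. Then $L\ge\sqrt{4\pi T}$, and the following hold.
\begin{itemize}
\item[(a)] There are $\theta\in\C$ with $\abs\theta=1$ and a set $G\subset[0,L]$, whose complement has measure at most $C\delta$, such that
\[
\re\big(\bar\theta\,\beta(\tau)\big)\ge c\,(\tau+\delta)^2\qquad\text{for all }\tau\in G.
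\]
\item[(b)] We have $\abs{x(L-\ell)}\ge\ell/2$ whenever $C\delta\le\ell\le c$.
\end{itemize}
\end{lemma}

\begin{proof}
\textit{Step 1.} We compare $x$ with a circle, following Hurwitz's proof of the isoperimetric inequality. Let $R=L/2\pi$ and write $\dot x=\sum_{k\ne0}c_ke^{ik\tau/R}$. Then
\[
\sum_k\abs{c_k}^2\le1,\qquad T=\pi R^2\sum_k\frac{\abs{c_k}^2}{k}.
\]
In particular $L\ge\sqrt{4\pi T}$, so that $c\le R\le C$. With $\kappa:=\sum_{k\neq1}\abs{c_k}^2$ we get
\[
1-C\delta\le\frac{4\pi T}{L^2}\le\abs{c_1}^2+\frac\kappa2\le1-\frac\kappa2 .
\]
Therefore $\kappa\le C\delta$ and $\abs{c_1}\ge1-C\delta$. Let $\theta=c_1/\abs{c_1}$ and $x_*(\tau)=-i\theta R\,(e^{i\tau/R}-1)$. Then
\begin{equation}\label{ltwo}
\int_0^L\abs{\dot x-\dot x_*}^2\le C\delta .
\end{equation}
Define $t_*$ and $\beta_*$ from $x_*$ as in \eqref{beta}. The Cauchy--Schwarz inequality gives $\abs{x-x_*}\le C\sqrt{\delta\tau}$ and $\abs{t-t_*}\le C\tau\sqrt{\delta\tau}$. Hence
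\begin{equation}\label{betaerr}
\abs{\beta-\beta_*}\le C\tau^2\Big(\sqrt{\delta/\tau}+\abs{\dot x-\dot x_*}\Big).
\end{equation}

\step{Step 2.} We prove (a). With $\varphi=\tau/R$ one computes
\[
\dot x_*=\theta e^{i\varphi},\qquad t_*=\tfrac12R^2(\varphi-\sin\varphi),\qquad x_*^2\,\dot{\bar x}_*=\theta R^2(2-2\cos\varphi).
\]
Thus $\re(\bar\theta\beta_*)=R^2\chi(\varphi)$, where
\[
\chi(\varphi):=2-2\cos\varphi+\tfrac12(\varphi-\sin\varphi)\cos\varphi .
\]
The function $\chi$ is positive on $(0,2\pi]$. Indeed, where $\cos\varphi\ge0$ both terms are nonnegative and they do not vanish together. Where $\cos\varphi<0$ we have $\frac12(\varphi-\sin\varphi)<3$, so that $\chi\ge2-\abs{\cos\varphi}\ge1$. Since $\chi(\varphi)/\varphi^2\to1$ as $\varphi\to0$, we conclude that $\re(\bar\theta\beta_*)\ge c\tau^2$.

Let $G$ be the set where $\tau\ge K\delta$ and $\abs{\dot x-\dot x_*}\le K^{-1}$. If $K\ge1$ is a large enough constant, \eqref{betaerr} gives the required inequality on $G$. By \eqref{ltwo}, the complement of $G$ has measure at most $K\delta+CK^2\delta$.

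\step{Step 3.} Since $x(L)=x_*(L)=0$, \eqref{ltwo} also gives $\abs{x-x_*}(L-\ell)\le C\sqrt{\delta\ell}$. Moreover $\abs{x_*(L-\ell)}=2R\sin(\ell/2R)\ge\frac34\ell$ for $\ell\le R$. This proves (b).
\end{proof}

\subsection{A rigidity inequality}

For a bounded function $P\colon[0,L]\to\C$ set
\[
\nd P:=\operatorname*{ess\,sup}_{0\le\tau\le L}\,(\tau+\delta)\abs{P(\tau)} .
\]
The next inequality gains a full factor $\delta$ and has the same norm on both sides. It can therefore be iterated.

\begin{proposition}\label{rigid}
Let $x$ be $\delta$-circular, with $0<\delta\le c$, and let $P\colon[0,L]\to\C$ be Lipschitz. If $\int_0^L\abs P^2\beta\,d\tau=0$, then
\[
\nd P\le C\delta\,\nd{\dot P}.
\]
\end{proposition}

\begin{proof}
Let $M=\nd P$ be attained at $\tau_0$. Suppose that $M>4K\delta\nd{\dot P}$, where $K$ is a large constant to be fixed below. We may assume that $K\delta\le L/4$. Let $I$ be the interval of length $K\delta$ having $\tau_0$ as its left endpoint if $\tau_0\le L/2$, and as its right endpoint otherwise. Then $I\subset[0,L]$ and $\tau+\delta\ge\frac12(\tau_0+\delta)$ on $I$. Hence, for $\tau\in I$,
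\[
\abs{P(\tau)}\ge\frac{M-2K\delta\nd{\dot P}}{\tau_0+\delta}\ge\frac{M}{2(\tau_0+\delta)},\qquad\text{so that}\qquad(\tau+\delta)\abs{P(\tau)}\ge\frac M4 .
\]
Take $\theta$ and $G$ from Lemma~\ref{circle}. The function $\abs P^2\re(\bar\theta\beta)$ is nonnegative on $G$, at least $cM^2$ on $G\cap I$, and at least $-2M^2$ almost everywhere. Therefore
\[
0=\int_0^L\abs P^2\re(\bar\theta\beta)\,d\tau\ge cM^2(K-C)\delta-CM^2\delta .
\]
Since $M>0$, this is impossible if $K$ is large enough.
\end{proof}

\section{Arithmetic constraints on short paths}

In this section we define the family of vector fields. We then show that, on the fixed set of its symmetry, a small value of $\varrho$ forces certain ratios of coordinates to be almost integers.

\subsection{The vector fields}

We describe a triangular family by writing down the equations \eqref{triang}. A complex coordinate stands for two real ones. There are four groups of coordinates.

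\paragraph{The Heisenberg coordinates.}
These are $x\in\C$, which is horizontal, and $t\in\R$, with
\begin{equation}\label{eqt}
\dot t=\tfrac12\im(\bar x\dot x).
\end{equation}

\paragraph{The registers.}
Consider the real symbols $a_j,g_j,v_j$ and the complex symbols $w,b_j$, where $0\le j\le61$. We call them \emph{registers}. To each register $f$ we attach eight coordinates $f^{[0]},\dots,f^{[7]}$, real or complex according to $f$. The coordinate $f^{[7]}$ is horizontal, and
\begin{equation}\label{eqf}
\dot f^{[k]}=f^{[k+1]}\,\dot t\qquad(0\le k\le6).
\end{equation}
We write $f$ for $f^{[0]}$, and we set
\[
\D f:=t^2f^{[1]}-16\,t\,f .
\]
Along a horizontal path, as long as $t>0$, we have
\begin{equation}\label{Dmeaning}
\frac{d}{d\tau}\big(t^{-16}f\big)=t^{-18}\,(\D f)\,\dot t .
\end{equation}
Let $\mathcal E$ be the following list of polynomials, where $j$ takes all values for which the expressions make sense:
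\begin{align}
&\D a_j, &&\D g_j,\label{E1}\\
&g_0a_{j+1}-a_0a_j, &&t^{16}a_{40}-a_0^2,\label{E2}\\
&\D w+iw, &&a_j\,\D b_j+ig_jb_j,\label{E3}\\
&\abs{b_j}^2-a_0^2, &&a_0\im b_j-v_j\im w.\label{E4}
\end{align}
Let $\partial$ be the formal derivative with respect to $t$, that is, the derivation with $\partial t=1$ and $\partial f^{[k]}=f^{[k+1]}$. Each $E\in\mathcal E$ involves only $t$, $f^{[0]}$ and $f^{[1]}$. So $E,\partial E,\dots,\partial^6E$ are polynomials in our coordinates, and along horizontal paths
\begin{equation}\label{chainE}
\frac d{d\tau}\,\partial^kE=(\partial^{k+1}E)\,\dot t\qquad(0\le k\le5).
\end{equation}

\paragraph{The end condition.}
Let $h\in\R$ be a further horizontal coordinate, and define the polynomials
\begin{equation}\label{defF}
F:=t\,a_0-\sum_{j=1}^{61}g_j,\qquad q_1:=F-\abs x^2h .
\end{equation}
We add coordinates $q_2,\dots,q_7\in\C$ with
\begin{equation}\label{eqq}
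\dot q_{k+1}=q_k\,\dot x\qquad(1\le k\le6).
\end{equation}

\paragraph{The constraints.}
Let $\mathcal P$ consist of $q_1,\dots,q_7$ and of the polynomials $\partial^kE$ with $E\in\mathcal E$ and $0\le k\le6$. For each $P\in\mathcal P$ we add a coordinate $z_P\in\C$ with
\begin{equation}\label{eqz}
\dot z_P=\abs P^2\,\big(x^2\,\dot{\bar x}+t\,\dot x\big).
\end{equation}

\medskip
Equations \eqref{eqt}, \eqref{eqf}, \eqref{eqq} and \eqref{eqz} define a triangular family in some $\R^D$. Its $315$ real horizontal coordinates are given by $x$, $h$ and the $f^{[7]}$. From now on $\Orb$ and $\varrho$ refer to this family.

Let $\omega=e^{2\pi i/7}$. Let $\sigma$ be the linear map of $\R^D$ given by
\[
x\mapsto\omega x,\qquad q_k\mapsto\omega^{k-1}q_k\quad(2\le k\le7),\qquad z_P\mapsto\omega z_P,
\]
all other coordinates being fixed. Each $\abs P^2$ is invariant under $\sigma$, so $\sigma$ maps horizontal paths to horizontal paths of the same length. It has order $7$, and its fixed set is the linear subspace
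\[
\Sigma:=\{x=0,\ \ q_2=\dots=q_7=0,\ \ z_P=0\text{ for all }P\in\mathcal P\}.
\]
At points where $t>0$ and $a_j>0$ for all $j$, we define
\[
\alpha_j:=t^{-16}a_j,\qquad\lambda_j:=g_j/a_j\qquad(0\le j\le61).
\]

\begin{remark}
Suppose that the registers are functions of $t$ which annihilate $\mathcal E$ exactly, with $a_j>0$. By \eqref{E1}, the $\alpha_j$ and $\lambda_j$ are constant. By \eqref{E2}, $\alpha_j=\lambda_0^{-40-j}$. By \eqref{E3}, $w$ and $b_j$ are constant multiples of $t^{16}e^{i/t}$ and $t^{16}e^{i\lambda_j/t}$. By \eqref{E4}, $b_j\neq0$ and $\im b_j$ vanishes wherever $\im w$ does, which forces $\lambda_j\in\Z$. Finally, if $q_1=0$, then the loop $x$ can close up at a positive value of $t$ only when $t=\sum_{j\geq 1}\lambda_j\lambda_0^{-j}$. The two results below make this quantitative.
\end{remark}

\subsection{Almost minimizing paths}

Here is the main estimate of the paper.

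\begin{theorem}\label{arith}
Let $N\ge N_0(A)$ be a real number. Let $p\in\Sigma$, write $T=t(p)$, and assume that
\begin{equation}\label{hyp}
\begin{gathered}
A^{-1}\le T\le A,\qquad\varrho(p)<\sqrt{4\pi T}+N^{-60},\\
\tfrac12\le N^{40+j}\alpha_j\le2,\qquad\abs{\lambda_j}\le AN\qquad(0\le j\le61),
\end{gathered}
\end{equation}
where $\alpha_j$ and $\lambda_j$ are evaluated at $p$. Then $cN\le\lambda_0\le AN$ and, for $0\le j\le61$,
\begin{align}
\dist(\lambda_j,\Z)&\le CN^{-278},\label{conc1}\\
\abs{\lambda_0^{40+j}\alpha_j-1}&\le CN^{-279},\label{conc2}\\
\Big\lvert T-\sum_{k=1}^{61}\lambda_k\lambda_0^{-k}\Big\rvert&\le CN^{-65}.\label{conc3}
\end{align}
\end{theorem}

\begin{proof}
Put $\delta=N^{-60}$. Choose a horizontal path from $0$ to $p$, defined on $[0,L]$, with $\abs u\le1$ and $L\le\sqrt{4\pi T}+\delta$. Since $x(p)=0$, its component $x$ is $\delta$-circular. All coordinates and their time derivatives are bounded by $C$ along the path. In this proof $\alpha_j$ and $\lambda_j$ always denote the values at $p$. We argue in four steps.

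\step{Step 1. The equations hold up to $O(N^{-420})$.}
Since $z_P(p)=0$, Proposition~\ref{rigid} applies to every $P\in\mathcal P$. For $E\in\mathcal E$ it gives $\nd{\partial^6E}\le C\delta$ and, by \eqref{chainE},
\[
\nd{\partial^kE}\le C\delta\,\nd{\partial^{k+1}E}\qquad(0\le k\le5).
\]
In the same way $\nd{q_1}\le C\delta$ and, by \eqref{eqq}, $\nd{q_{k+1}}\le C\delta\nd{q_k}$. Thus
\begin{equation}\label{seven}
\nd E\le C\delta^7\quad(E\in\mathcal E),\qquad\nd{q_7}\le C\delta^7 .
\end{equation}

Let $T'=(T^{-1}+2\pi)^{-1}$. Let $\tau_1$ be the last time at which $t=T'$, and put $I=[\tau_1,L]$. On $I$ we have $c\le t\le C$, and also $\tau\ge c$, because $t\le\tau^2/4$. Hence
\begin{equation}\label{small}
\abs E\le CN^{-420}\qquad\text{on $I$, for all }E\in\mathcal E .
\end{equation}
We do not claim that $t$ is monotone on $I$. By continuity, however, $1/t$ takes on $I$ every value in $[T^{-1},T^{-1}+2\pi]$.

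\step{Step 2. The end condition.}
We prove that
\begin{equation}\label{endcond}
\abs{F(p)}\le C\delta^{7/4}=CN^{-105}.
\end{equation}
Since $x(L)=0$, we have $\abs{x(\tau)}\le L-\tau$, and so $\abs{\dot t(\tau)}\le L-\tau$. As $\dot F=(\partial F)\dot t$ and $h$ is bounded, \eqref{defF} gives
\[
q_1(\tau)=F(p)+O\big((L-\tau)^2\big).
\]
The coordinates $x,q_2,\dots,q_7$ vanish at time $L$. Integrating \eqref{eqq} backwards from $L$, we obtain by induction
\[
q_k(\tau)=F(p)\,\frac{x(\tau)^{k-1}}{(k-1)!}+O\big((L-\tau)^{k+1}\big)\qquad(1\le k\le7).
\]
Take $k=7$ and $\tau=L-\ell$ with $\ell=\delta^{7/8}$. Lemma~\ref{circle}(b) and \eqref{seven} give $\abs{F(p)}\,\ell^6\le C\delta^7+C\ell^8$, which is \eqref{endcond}.

\step{Step 3. Proof of \eqref{conc1}.}
All estimates in this step are on $I$. By \eqref{Dmeaning}, \eqref{E1} and \eqref{small},
\[
a_j=t^{16}\alpha_j+O(N^{-420}),\qquad g_j=t^{16}\lambda_j\alpha_j+O(N^{-420}).
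\]
In particular $a_0\ge cN^{-40}$, $a_j\ge cN^{-101}$ and $g_j-\lambda_ja_j=O(N^{-419})$. Since $b_j$ is bounded, the second polynomial in \eqref{E3} now yields
\[
\D b_j+i\lambda_jb_j=O(N^{-318}).
\]
For a register $f$ and a real constant $\lambda$, \eqref{Dmeaning} gives
\[
\frac d{d\tau}\big(t^{-16}e^{-i\lambda/t}f\big)=t^{-18}e^{-i\lambda/t}\,(\D f+i\lambda f)\,\dot t .
\]
We apply this to $b_j$ with $\lambda=\lambda_j$, and to $w$ with $\lambda=1$. We find constants $B_j,W\in\C$ such that
\begin{equation}\label{osc}
b_j=t^{16}e^{i\lambda_j/t}B_j+O(N^{-318}),\qquad w=t^{16}e^{i/t}W+O(N^{-420}).
\end{equation}
The first polynomial in \eqref{E4} shows that $\abs{B_j}\ge cN^{-40}$.

Choose $\psi\in[T^{-1},T^{-1}+\pi]$ with $\im(e^{i\psi}W)=0$. There are times in $I$ at which $1/t$ equals $\psi$ and $\psi+\pi$, and at both of them $\im w=O(N^{-420})$. Since $v_j$ is bounded, the second polynomial in \eqref{E4} gives $\im b_j=O(N^{-380})$ at these two times. Let $\zeta=e^{i\lambda_j\psi}B_j$. By \eqref{osc}, both $\im\zeta$ and $\im(e^{i\pi\lambda_j}\zeta)$ are $O(N^{-318})$. The subtraction formula for the sine gives
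\[
\abs\zeta\,\abs{\sin\pi\lambda_j}\le\abs{\im\zeta}+\abs{\im(e^{i\pi\lambda_j}\zeta)} .
\]
So $\abs{\sin\pi\lambda_j}\le CN^{-278}$, which is \eqref{conc1}.

\step{Step 4. Proof of \eqref{conc2} and \eqref{conc3}.}
Evaluating \eqref{E2} at $p$ and using \eqref{small}, we get
\[
\lambda_0\alpha_0\alpha_{j+1}=\alpha_0\alpha_j+O(N^{-420}),\qquad\alpha_{40}=\alpha_0^2+O(N^{-420}).
\]
Since $\alpha_0\alpha_j\ge cN^{-141}$, the first relation says that $\lambda_0\alpha_{j+1}/\alpha_j=1+O(N^{-279})$. Hence $\lambda_0\ge cN$ and
\begin{equation}\label{ratio}
\alpha_j=\alpha_0\lambda_0^{-j}\big(1+O(N^{-279})\big).
\end{equation}
Comparing the case $j=40$ with the second relation, we find $\alpha_0=\lambda_0^{-40}(1+O(N^{-279}))$. This proves \eqref{conc2}. Finally,
\[
F(p)=T^{16}\alpha_0\Big(T-\sum_{k=1}^{61}\lambda_k\frac{\alpha_k}{\alpha_0}\Big).
\]
By \eqref{endcond}, the expression in parentheses is $O(N^{-65})$. Since $\abs{\lambda_k\lambda_0^{-k}}\le C$ for $k\ge1$, estimate \eqref{conc3} follows from \eqref{ratio}.
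\end{proof}

\subsection{Model paths}

Conversely, every admissible choice of integers is realized by a path which is only slightly longer than a Heisenberg geodesic.

\begin{proposition}\label{model}
Let $N\ge2$ be an integer and put $m_0=N$. Let $m_1,\dots,m_{61}$ be integers in $[0,AN]$, and assume that $T:=\sum_{j=1}^{61}m_jN^{-j}$ belongs to $[A^{-1},A]$. Then there is $p\in\Sigma$ such that
\[
t(p)=T,\qquad\alpha_j(p)=N^{-40-j},\qquad\lambda_j(p)=m_j,\qquad\varrho(p)\le\sqrt{4\pi T}+CN^{-62}.
\]
\end{proposition}

\begin{proof}
Consider the following functions of $t\in(0,T]$:
\begin{gather*}
a_j=N^{-40-j}t^{16},\qquad g_j=m_ja_j,\\
w=a_0e^{i/t},\qquad b_j=a_0e^{im_j/t},\qquad v_j=a_0\sum_{l=0}^{m_j-1}e^{i(m_j-1-2l)/t}.
\end{gather*}
The function $v_j$ is real and $v_j\sin(1/t)=a_0\sin(m_j/t)$. Replacing each $f^{[k]}$ by the derivative $f^{(k)}(t)$, one checks at once that all the polynomials \eqref{E1}--\eqref{E4} vanish identically in $t$. Hence so do all the $\partial^kE$.

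For $\mu\in\R$ and $k\le8$, the $k$-th derivative of $t^{16}e^{i\mu/t}$ is bounded by $C(1+\abs\mu)^kt^{16-2k}$. Therefore each register $f$ extends to a function in $C^7([0,T])$ with $f^{(k)}(0)=0$ for $k\le7$, and
\begin{equation}\label{cheap}
\abs{f^{(8)}}\le CN^{-31}\qquad\text{on }(0,T].
\end{equation}
The largest contribution comes from $v_j$, which is $N^{-40}$ times a sum of at most $AN$ terms with $\abs\mu\le AN$.

Let $R=\sqrt{T/\pi}$, $\tau\in[0,2\pi R]$ and $\varphi=\tau/R$. Define
\[
x=-iR(e^{i\varphi}-1),\qquad t=T\eta(\varphi),\qquad\text{where }\eta(\varphi)=\frac{\varphi-\sin\varphi}{2\pi},
\]
and let $f^{[k]}=f^{(k)}(t(\tau))$. Then \eqref{eqt} and \eqref{eqf} hold, and $F=N^{-40}t^{16}(t-T)$. Put
\[
h:=\frac F{\abs x^2}=\pi N^{-40}T^{16}\,\frac{\eta(\varphi)^{16}(\eta(\varphi)-1)}{2-2\cos\varphi}.
\]
The functions $\eta$ and $\eta-1$ have zeros of order three at $0$ and at $2\pi$ respectively. Hence $h$ is smooth on $[0,2\pi R]$, with $h(0)=0$ and $\abs{\dot h}\le CN^{-40}$.

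Now $q_1\equiv0$. Setting all the $q_k$ and $z_P$ equal to zero, we obtain a horizontal path from the origin to a point $p\in\Sigma$ with the required coordinates. We have $\abs{\dot x}=1$, and by \eqref{cheap} the other horizontal coordinates move with speed at most $CN^{-31}$. So the length of the path is at most $2\pi R\,(1+CN^{-62})$.
\end{proof}

\section{Applications to control balls}

Everything now follows from the ordering of four scales,
\[
N^{-65}\ll N^{-62}\ll N^{-61}\ll N^{-60}.
\]
From left to right, these are the accuracy in \eqref{conc3}, the extra length of a model path, the spacing of the available values of $T$, and the extra length allowed in Theorem~\ref{arith}.

\begin{theorem}\label{islands}
For every $r>0$ there are pairwise disjoint, relatively open sets $U_N\subset\Sigma$, indexed by all sufficiently large integers $N$, such that:
\begin{itemize}
\item[(a)] every point $p$ in the closure of $U_N$ with $\varrho(p)\le r$ belongs to $U_N$;
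\item[(b)] $U_N$ contains a point with $\varrho<r$ and a point with $\varrho=r$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $T_*=r^2/4\pi$ and fix $A\ge2$ with $A^{-1}<T_*<A$. For large $N$, let $T_N$ be the integer multiple of $N^{-61}$ such that
\[
N^{-61}\le T_*-T_N<2N^{-61}.
\]
Expand it in base $N$ as $T_N=\sum_{j=1}^{61}m_jN^{-j}$, with $m_1=\lfloor NT_N\rfloor$ and $0\le m_j<N$ for $j\ge2$. Put $m_0=N$. Let $U_N$ be the set of points of $\Sigma$ where
\begin{equation}\label{box}
\abs{t-T_N}<N^{-61},\qquad\tfrac12<N^{40+j}\alpha_j<2,\qquad\abs{\lambda_j-m_j}<\tfrac14\qquad(0\le j\le61).
\end{equation}
These sets are open in $\Sigma$. They are pairwise disjoint, because $\abs{\lambda_0-N}<\frac14$ on $U_N$.

\step{Proof of (a).}
Such a point $p$ satisfies the inequalities \eqref{box} in their non-strict form. In particular $T:=t(p)\ge T_*-3N^{-61}$, and so
\[
\varrho(p)\le r\le\sqrt{4\pi T}+CN^{-61}<\sqrt{4\pi T}+N^{-60}
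\]
for large $N$. Thus \eqref{hyp} holds. The integer nearest to $\lambda_j$ is $m_j$, so \eqref{conc1} gives $\lambda_j=m_j+O(N^{-278})$. Then \eqref{conc2} and \eqref{conc3} give
\[
N^{40+j}\alpha_j=1+O(N^{-278}),\qquad T=T_N+O(N^{-65}).
\]
For large $N$ all the inequalities \eqref{box} are therefore strict.

\step{Proof of (b).}
Proposition~\ref{model} provides a point $p_N\in U_N$ with
\[
\varrho(p_N)\le\sqrt{4\pi T_N}+CN^{-62}\le r-cN^{-61}+CN^{-62}<r .
\]
The velocity $\dot h$ appears in none of \eqref{eqt}, \eqref{eqf}, \eqref{eqq} and \eqref{eqz}. Hence the line through $p_N$ parallel to the $h$-axis is horizontal. It is contained in $U_N$. On this line $\varrho$ is $1$-Lipschitz and $\varrho\ge\abs h$, so $\varrho$ takes the value $r$ there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\H=\{\widetilde X_j\}$ and $\iota\colon\R^n\to\Orb$ be given by Lemma~\ref{orbit}(a) for the family of Section~3. The map $\widetilde\sigma=\iota^{-1}\sigma\iota$ fixes the origin, satisfies $\widetilde\sigma^7=\mathrm{id}$ and is an isometry of $\dcc$. By the Chow--Rashevskii theorem $\dcc$ induces the Euclidean topology, so $\widetilde\sigma$ is a homeomorphism of $\R^n$.

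Let $Y$ be any of the three sets in the statement. It is invariant under $\widetilde\sigma$, and its fixed set is $Y\cap\iota^{-1}(\Sigma)$. Since $\iota$ is continuous, Theorem~\ref{islands} shows that the sets $Y\cap\iota^{-1}(U_N)$ are disjoint, nonempty, and both open and closed in this fixed set. By Theorem~\ref{smith}, the cohomology of $Y$ is infinite-dimensional.

The last assertion follows because finite complexes and compact topological manifolds have finite-dimensional \v{C}ech cohomology, which is a homotopy invariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{carnot}]
Take $\F$ and $\Pi$ from Lemma~\ref{orbit}(b), and let $B_\F$ be the open unit ball centered at the identity. The set $V=\Pi^{-1}(\Sigma)$ is algebraic, and $\Pi$ maps $V\cap B_\F$ onto $\Sigma\cap\{\varrho<1\}$. The latter set has infinitely many connected components by Theorem~\ref{islands}, hence so has $V\cap B_\F$. A set definable in an o-minimal structure has finitely many components \cite{vdD}. The unit ball, the unit sphere and the distance are definable from one another by means of the dilations and the group law, which are polynomial. This proves (i).

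To prove (ii), note that $\varrho$ is definable from $B_\F$, by Lemma~\ref{orbit}(b). Take $A=2$. Let $\Lambda$ be the set of the numbers $\lambda_0(p)$, where $p\in\Sigma$ satisfies \eqref{hyp} for some real $N\ge N_0$. This set is definable. It contains all large integers, by Proposition~\ref{model} with $m_1=N$ and $m_j=0$ for $j\ge2$. By \eqref{conc1} and the bound $\lambda_0\le2N$, we have $\dist(\lambda,\Z)\to0$ as $\lambda\to+\infty$ in $\Lambda$. Therefore a real number $s$ is an integer if and only if, for every $\varepsilon>0$, there are $\lambda,\lambda'\in\Lambda$ larger than $1/\varepsilon$ with $\abs{\lambda-\lambda'-s}<\varepsilon$.
\end{proof}

\begin{remark}
On a smooth complete Riemannian manifold, almost every sphere with a given center is a Lipschitz hypersurface \cite{Rif}. Theorem~\ref{main} shows that no statement of this kind, even a purely topological one, holds for general control distances. The mechanism needs paths with arbitrarily many oscillations, and so it uses the infinite dimension of the space of controls. In this respect it resembles Kupka's counterexample to the Morse--Sard theorem in Hilbert space \cite{Kup}.
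\end{remark}

\appendix
\section{Appendix}

\paragraph{The orbit of a triangular family.}
We prove Lemma~\ref{orbit}. Give weight $1$ to the horizontal coordinates. Inductively, give each further coordinate $y_k$ a weight larger than the weighted degrees of all the $P_{kj}$. Each $X_j$ then lowers the weighted degree of polynomials. If $s$ is the largest weight, all commutators of length greater than $s$ vanish.

Let $\F$ be the free Carnot group of step $s$ with left-invariant generators $Z_1,\dots,Z_m$. The assignment $Z_j\mapsto X_j$ extends to a Lie algebra homomorphism $Z\mapsto X_Z$. The flow of $X_Z$ is given by the finite sum
\[
y_k\circ e^{X_Z}=\sum_{l\le s}\frac1{l!}\,X_Z^l\,y_k .
\]
We thus obtain a polynomial right action $y\cdot\exp Z=e^{X_Z}y$ of $\F$ on $\R^D$. Put $\Pi(g)=0\cdot g$. Then $\Pi$ maps the horizontal path of $\F$ issuing from the identity with control $u$ to the solution of \eqref{triang} issuing from the origin with the same control. Since any two points of $\F$ are joined by a horizontal path, (b) follows.

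The stabilizer $H$ of the origin is a closed subgroup of $\F$. It is connected. Indeed, if $\exp Z\in H$, then the polynomial curve $\tau\mapsto0\cdot\exp(\tau Z)$ is periodic, hence constant. A weak Malcev basis through the Lie algebra of $H$ identifies $H\backslash\F$ with $\R^n$, in such a way that the action of $\F$ is polynomial and the projection $\F\to\R^n$ is polynomial with a polynomial section; see \cite[Sections 1.1--1.2]{CG}. Let $\iota\colon\R^n\to\Orb$ be the bijection induced by $\Pi$, and let $\widetilde X_j$ be the vector field on $\R^n$ induced by $Z_j$.

These vector fields are polynomial, are $\iota$-related to the $X_j$, and generate a nilpotent Lie algebra. They satisfy H\"ormander's condition because the action is transitive. They are pointwise independent because $\widetilde X_j(y_k\circ\iota)=\delta_{jk}$ for $j,k\le m$. Horizontal paths in $\R^n$ and in $\Orb$ are the projections of the horizontal paths of $\F$ with the same controls, so $\iota$ identifies them. Finally, closed balls in $\R^n$ are images of closed balls of $\F$, which are compact. This proves (a).

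\begin{thebibliography}{99}
\footnotesize

\bibitem{Agr} A.~Agrachev, \emph{Compactness for sub-Riemannian length-minimizers and subanalyticity}, Rend. Sem. Mat. Univ. Politec. Torino \textbf{56} (1998), 1--12.

\bibitem{ABCK} A.~Agrachev, B.~Bonnard, M.~Chyba and I.~Kupka, \emph{Sub-Riemannian sphere in Martinet flat case}, ESAIM Control Optim. Calc. Var. \textbf{2} (1997), 377--448.

\bibitem{Bar} Yu.~Baryshnikov, \emph{On small Carnot--Carath\'eodory spheres}, Geom. Funct. Anal. \textbf{10} (2000), 259--265.

\bibitem{Bel} A.~Bella\"iche, \emph{The tangent space in sub-Riemannian geometry}, Sub-Riemannian geometry, Progr. Math. 144, Birkh\"auser, 1996, 1--78.

\bibitem{BT} B.~Bonnard and E.~Tr\'elat, \emph{On the role of abnormal minimizers in sub-Riemannian geometry}, Ann. Fac. Sci. Toulouse Math. \textbf{10} (2001), 405--491.

\bibitem{BBP} M.~Bramanti, L.~Brandolini and M.~Pedroni, \emph{Basic properties of nonsmooth H\"ormander's vector fields and Poincar\'e's inequality}, Forum Math. \textbf{25} (2013), 703--769.

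\bibitem{Bre} G.~E.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{CJM} Y.~Chitour, F.~Jean, R.~Monti, L.~Rifford, L.~Sacchelli, M.~Sigalotti and A.~Socionovo, \emph{Not all sub-Riemannian minimizing geodesics are smooth}, arXiv:2501.18920.

\bibitem{CG} L.~Corwin and F.~P.~Greenleaf, \emph{Representations of nilpotent Lie groups and their applications. Part I}, Cambridge University Press, 1990.

\bibitem{DL} J.~Denef and L.~Lipshitz, \emph{Decision problems for differential equations}, J. Symbolic Logic \textbf{54} (1989), 941--950.

\bibitem{vdD} L.~van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem{EBLD} S.~Eriksson-Bique and E.~Le Donne, \emph{Non-smooth sub-Riemannian manifolds with non-integer dimension and a Poincar\'e inequality}, arXiv:2610.17863.

\bibitem{Flo} E.~E.~Floyd, \emph{On periodic maps and the Euler characteristics of associated spaces}, Trans. Amer. Math. Soc. \textbf{72} (1952), 138--147.

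\bibitem{Hak} E.~Hakavuori, \emph{ODE trajectories as abnormal curves in Carnot groups}, J. Differential Equations \textbf{300} (2021), 458--486.

\bibitem{Kup} I.~Kupka, \emph{Counterexample to the Morse--Sard theorem in the case of infinite-dimensional manifolds}, Proc. Amer. Math. Soc. \textbf{16} (1965), 954--957.

\bibitem{LD} E.~Le Donne, \emph{Lecture notes on sub-Riemannian geometry}, unpublished notes.

\bibitem{LDNG} E.~Le Donne and S.~Nicolussi Golo, \emph{Regularity properties of spheres in homogeneous groups}, Trans. Amer. Math. Soc. \textbf{370} (2018), 2057--2084.

\bibitem{LS} W.~Liu and H.~J.~Sussmann, \emph{Shortest paths for sub-Riemannian metrics on rank-two distributions}, Mem. Amer. Math. Soc. \textbf{118} (1995), no.~564.

\bibitem{MM12} A.~Montanari and D.~Morbidelli, \emph{Nonsmooth H\"ormander vector fields and their control balls}, Trans. Amer. Math. Soc. \textbf{364} (2012), 2339--2375.

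\bibitem{MM14} A.~Montanari and D.~Morbidelli, \emph{Generalized Jacobi identities and ball-box theorem for horizontally regular vector fields}, arXiv:1201.5209.

\bibitem{Mon94} R.~Montgomery, \emph{Abnormal minimizers}, SIAM J. Control Optim. \textbf{32} (1994), 1605--1620.

\bibitem{Mon02} R.~Montgomery, \emph{A tour of subriemannian geometries, their geodesics and applications}, Math. Surveys Monogr. 91, Amer. Math. Soc., 2002.

\bibitem{NSW} A.~Nagel, E.~M.~Stein and S.~Wainger, \emph{Balls and metrics defined by vector fields. I. Basic properties}, Acta Math. \textbf{155} (1985), 103--147.

\bibitem{Rif} L.~Rifford, \emph{A Morse--Sard theorem for the distance function on Riemannian manifolds}, Manuscripta Math. \textbf{113} (2004), 251--265.

\bibitem{Tur} S.~T\"ureli, \emph{The ball-box theorem for a class of non-differentiable tangent subbundles}, arXiv:1606.00628.

\end{thebibliography}

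\end{document}
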